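\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{coroA}[theoA]{Corollary}
\newtheorem{lemm}{Lemma}[subsection]
\newtheorem{prop}[lemm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Symb}{\mathrm{Symb}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\title{Simple zeros of $p$-adic $L$-functions and $p$-adic heights in large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two sides of the $p$-adic Gross--Zagier formula are conjectured to be nonzero in analytic rank one. We prove their non-vanishing for $\gg\sqrt N/\log N$ ordinary newforms of each large prime tame level $N$, in every weight $k\equiv 2 \bmod 2(p-1)$. Here $p\geq5$, and for four values of $p$ one congruence class of $N$ is excluded. None of these forms has complex multiplication. We also prove an analogue in the presence of an exceptional zero.
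\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

The $p$-adic Gross--Zagier formula equates the central derivative of a $p$-adic $L$-function with the $p$-adic height of a Heegner class. After the work of Perrin-Riou \cite{PR}, Nekov\'a\v r \cite{Ne}, Kobayashi \cite{Ko} and Disegni \cite{D1,D2}, it is available in great generality. Its applications require its two sides to be nonzero. This is predicted by conjectures of Schneider \cite{Sch} on heights, of Mazur--Tate--Teitelbaum \cite{MTT} on orders of vanishing, and of Greenberg \cite{Gr} on Hida families.

With complex multiplication, non-vanishing theorems were proved by Bertrand \cite{Be} and by Burungale--Disegni \cite{BD}. For ordinary forms without complex multiplication, the closest earlier results are the generic statements of \cite[\S 1.2]{D1} and \cite{D2}. They concern $p$-adic families through an elliptic curve with an exceptional zero, and they rest on the transcendence theorem of \cite{BDGP}.

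For complex derivatives, one obtains non-vanishing by averaging over all forms of a large level \cite{KM}. We show that averaging also works for $p$-adic derivatives, because the error term in a suitable first moment is \emph{$p$-adically} small when the level is large in the \emph{real} sense. As far as we know, it had not been proved before that even one form of each large level has the properties in Theorem~\ref{A}.

Our results fall short of the conjectures in two ways. They produce about $\sqrt N$ forms out of about $N$, and they do not decide the question for a form given in advance, such as that of a given elliptic curve.

\subsection{The main ideas in weight two}
Consider the newforms $f$ of weight $2$ and level $Np$ with $a_p(f)=-1$.

\subsubsection*{A cycle computing the derivative}
Modulo $p^n$, the modular symbol
$$\sum_{a\in(\Z/p^n)^\times}\log_p(Na^2)\,\{\infty,a/p^n\}$$
computes the central derivative of $\la N\ra^{(s-1)/2}L_p(f,s)$, up to a factor $\pm2$. This function is even or odd, so it has a simple zero whenever its derivative is nonzero (Lemma~\ref{parity}). It therefore suffices to show that the symbol has many independent Hecke translates (Lemma~\ref{count}). As in Merel's work on the winding element \cite{Me}, we detect independence by intersection numbers.

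\subsubsection*{An exactly ordinary test cycle}
The main difficulty is to discard the forms that are old at $p$, which need not be ordinary. Hida's projector involves arbitrarily high powers of $U_p$, and applying it would destroy any control of the intersections. Instead, we intersect with a cycle made of boundedly many geodesics which is already an eigenvector of $U_p$ (Lemma~\ref{new}). It is a twisted winding element, symmetrised so that an Euler factor kills its old part. Cycles of this kind underlie constructions of Darmon \cite{Da} and Darmon--Pozzi--Vonk \cite{DPV}.

\subsubsection*{Localisation at a cusp}
If $mp^n$ is small compared with $N$, our symbol meets the $m^{\rm th}$ Hecke translate of the test cycle only at the cusp $\infty$ (Lemma~\ref{cusp}). The intersection number is then a Bernoulli sum (Proposition~\ref{moment}). This formula is an analogue for $p$-adic derivatives of the stable averages of Michel--Ramakrishnan \cite{MR}. For suitable primes $\ell,\ell'\ll\sqrt N$, it vanishes on $T_\ell T_{\ell'}$ exactly when $\ell\neq\ell'$, which gives the independence.

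\subsection{Statement}\label{statement}
Fix a prime $p\geq5$ and embeddings of $\overline\Q$ into $\mathbf C$ and $\overline\Q_p$. Let $\omega$ be the Teichm\"uller character, and put $\la x\ra=x/\omega(x)$ for $x\in\Z_p^\times$.

\subsubsection*{Ordinary newforms}
For a prime $N\neq p$ and an even $k\geq2$, let $\cF_k(N)$ be the set of $p$-ordinary newforms of weight $k$, trivial character, and level $N$ or $Np$. The level $Np$ occurs only for $k=2$. These forms are special at $N$, so they do not have complex multiplication. We write $L_p(f,s)$ for the $p$-adic $L$-function of \cite{MTT}, on the branch containing the central value and with centre $s=k/2$. We call $f$ \emph{exceptional} if it has level $Np$ and $a_p(f)=1$.

\begin{theoA}\label{A}
There are constants $c,N_0>0$, depending only on $p$, with the following property. Let $N\geq N_0$ be a prime; if $p\in\{5,7,11,23\}$, assume that $N\not\equiv1\bmod (p+1)$. Then for every $k\geq2$ with $k\equiv2\bmod 2(p-1)$, at least $c\sqrt N/\log N$ forms $f\in\cF_k(N)$ have root number $-1$ and satisfy
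$$\ord_{s=k/2}L_p(f,s)=1.$$
For $k=2$, these forms may be taken of level $Np$ with $a_p(f)=-1$.
\end{theoA}

In weight two we can also prescribe a quadratic twist that does not vanish, and treat exceptional forms.

\begin{theoA}\label{B}
Let $E$ be an imaginary quadratic field in which $p$ is unramified, with quadratic character $\eta$. There are constants $c,N_0>0$, depending only on $p$ and $E$, with the following property. For every prime $N\geq N_0$ with $\eta(N)=\eta(p)$, at least $c\sqrt N/\log N$ newforms $f$ of weight $2$ and level $Np$ have root number $-1$ and satisfy
$$a_p(f)=\eta(p),\qquad L(f\otimes\eta,1)\neq0,\qquad
\ord_{s=1}L_p(f,s)=\begin{cases}1&\text{if $p$ is inert in $E$,}\\ 2&\text{if $p$ splits in $E$.}\end{cases}$$
\end{theoA}

These are the orders of vanishing predicted in \cite{MTT} for forms of analytic rank one.

\subsubsection*{Non-degeneracy of $p$-adic heights}
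Let $V_f$ be the selfdual $p$-adic Galois representation attached to $f$.

\begin{coroA}
For each of the forms counted in Theorem~\ref{A}, the Selmer group $H^1_f(\Q,V_f)$ has dimension one. It is spanned by a Heegner class whose cyclotomic $p$-adic height is nonzero.
\end{coroA}

\begin{proof}
If an ordinary, non-exceptional $f$ of root number $-1$ has $L_p'(f,k/2)\neq0$, then $H^1_f(\Q,V_f)$ contains a Heegner class of nonzero height \cite[Theorem A(1) and \S1.1.3]{D2}. (The auxiliary quadratic field may be chosen split at $p$.) Kato proved that $\dim H^1_f(\Q,V_f)\leq\ord_{s=k/2}L_p(f,s)$ \cite[Theorem 18.4]{Ka}.
\end{proof}

For $k=2$, this is Schneider's conjecture for the abelian variety attached to $f$, at the chosen $p$-adic embedding of its Hecke field. For $k>2$, the forms have level prime to $p$. In that case the non-vanishing of the complex derivative is not known to imply even the assertion on the dimension.

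\subsubsection*{Hida families}
Greenberg \cite{Gr} conjectured that the two-variable $p$-adic $L$-function of a Hida family of sign $-1$ vanishes to order exactly one along the central line.

\begin{coroA}
For $N$ as in Theorem~\ref{A}, the Hida families of tame level $N$ and sign $-1$ that satisfy this conjecture have total degree at least $c\sqrt N/\log N$ over weight space.
\end{coroA}

\begin{proof}
Let $f$ be one of the weight-two forms of Theorem~\ref{A}. The two-variable function of the family through $f$ specialises to a nonzero multiple of $L_p(f,s)$, and its functional equation has constant sign \cite{GS,Ki}. So it vanishes on the central line, and its normal derivative is nonzero at $f$. A family of degree $\delta$ contains at most $\delta$ such forms.
\end{proof}

\subsection{Organisation of the paper}
In \S\ref{sec2} we reduce Theorems~\ref{A} and~\ref{B} to a statement about a matrix of intersection numbers. That matrix is computed in \S\ref{sec3}. The appendix evaluates the Bernoulli sums that occur in it.

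\section{Structure of the proof}\label{sec2}

\subsection{Notation and setup}\label{notation}
Throughout, $k\equiv2\bmod 2(p-1)$ and $\Gamma=\Gamma_0(Np)$.

\subsubsection*{Homology}
Let $X=X_0(Np)(\mathbf C)$, and let
$$H=H_1(X,\Z)\ \subset\ H'=H_1(X,\mathrm{cusps};\Z).$$
The boundary map identifies $H'/H$ with the group of cuspidal divisors of degree zero. For $x,y\in\mathbf P^1(\Q)$, let $\{x,y\}\in H'$ be the class of the geodesic from $x$ to $y$. Two reduced fractions define the same cusp if and only if their denominators have the same greatest common divisor with $Np$.

We denote the intersection pairing on $H$ by a dot, with the convention that a downward path meets a rightward path with multiplicity $+1$. For $m$ prime to $Np$, the Hecke operator $T_m$ is selfadjoint, and
\begin{equation}\label{hecke}
T_m\{\infty,x\}=\sum_{AB=m}\ \sum_{j\bmod B}\Bigl\{\infty,\frac{Ax+j}{B}\Bigr\}.
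\end{equation}
For $Q\in\{p,N,Np\}$, the involution $w_Q$ is induced by any matrix of determinant $Q$ in $\smallmat{Q\Z}{\Z}{Np\Z}{Q\Z}$. These involutions preserve the pairing and commute with the $T_m$, and $w_Nw_p=w_{Np}$.

\subsubsection*{Modular symbols}
Let $V_k$ be the $\Z_p$-dual of the module of polynomials $P\in\Z_p[\tau]$ of degree at most $k-2$. An integral matrix $\gamma=\smallmat abcd$ of nonzero determinant acts by
$$(v|\gamma)(P)=v\Bigl((a-c\tau)^{k-2}P\Bigl(\frac{d\tau-b}{a-c\tau}\Bigr)\Bigr).$$
For a right $\Gamma$-module $W$, let $\Symb(W)=\mathrm{Hom}_\Gamma(\mathrm{Div}^0\mathbf P^1(\Q),W)$. Thus $\Symb(V_2)=\mathrm{Hom}(H',\Z_p)$. A superscript `$\ord$' denotes the image of the projector $\lim_j U_p^{j!}$.

To $\Phi\in\Symb(V_k)^{\ord}$ we attach the $\Z_p$-valued measure on $\Z_p$ given by
$$\mu_\Phi(a+p^n\Z_p)=(U_p^{-n}\Phi)\{\infty,a/p^n\}(1).$$

We recall the consequences of the Eichler--Shimura isomorphism that we need. The operators $T_\ell$ for $\ell\nmid Np$ act semisimply on $\Symb(V_k)^{\ord}\otimes\overline\Q_p$. Their systems of eigenvalues are those of the ordinary newforms of level dividing $Np$, together with the Eisenstein system $1+\ell^{k-1}$. For $f\in\cF_k(N)$, the eigenspace is spanned by two symbols $\Phi_f^\pm$, whose measures are respectively even and odd. For a suitable choice of period,
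\begin{equation}\label{Lp}
L_p(f,s)=\int_{\Z_p^\times}x^{k/2-1}\la x\ra^{s-k/2}\,d\mu_{\Phi_f^+}(x).
\end{equation}

\subsubsection*{Logarithms}
For $x\in\Z_p^\times$ put
$$\lambda(x)=p^{-1}\log_p(Nx^2),\qquad \kappa(x)=p^{-1}\log_p(x^2).$$
Then $\lambda(-1/(Nx))=-\lambda(x)$. For $n\geq2$, let $R_n=\Z/p^{n-1}$. The function $\kappa$ induces a surjective homomorphism $(\Z/p^n)^\times\to R_n$, and $\lambda$ induces a translate of it. Sums over $a$ will run through $(\Z/p^n)^\times$.

\subsubsection*{Test data}
A \emph{test datum} is a triple $(\eps,d,g)$, where $\eps=\pm1$, $d\geq3$ is an integer prime to $Np$, and $g\colon(\Z/d)^\times\to\Z$ satisfies
\begin{equation}\label{gcond}
g(-u)=-g(u),\qquad g(pu)=\eps g(u).
\end{equation}
We set $r=1$ if $\eps=-1$, and $r=2$ if $\eps=1$. Let $u\mapsto u^*=-(Npu)^{-1}$, an involution of $(\Z/d)^\times$, and put
$$g^\sharp(u)=g(u)-g(u^*).$$
This function also satisfies \eqref{gcond}. With $\beta(t)=t-\lfloor t\rfloor-\frac12$, define
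\begin{equation}\label{FS}
F(t)=\sum_{u}g^\sharp(u)\,\beta(t-u/d),\qquad
S_n=r\sum_a\lambda(a)^{r-1}F(a/p^n)\in R_n.
\end{equation}
As $\sum_u g^\sharp(u)=0$, the values of $F$ lie in $d^{-1}\Z\subset\Z_p$. Finally, define
$$e_g=\sum_u g(u)\{\infty,u/d\},\qquad z=e_g-\eps w_pe_g,\qquad
\Lambda_n=\sum_a\lambda(a)^r\{\infty,a/p^n\}\in H'\otimes R_n.$$
The fractions $u/d$ all define the same cusp, so $e_g$ and $z$ belong to $H$.

\subsection{The derivative as a linear functional}
For $r\in\{1,2\}$ and $\Phi\in\Symb(V_k)^{\ord}\otimes\overline\Q_p$, let
$$D_{k,r}(\Phi)=\int_{\Z_p^\times}x^{k/2-1}\lambda(x)^r\,d\mu_\Phi(x).$$

\begin{lemm}\label{parity}
Let $f\in\cF_k(N)$. Take $r=2$ if $f$ is exceptional, and $r=1$ otherwise. If $D_{k,r}$ is nonzero on the $f$-eigenspace, then $f$ has root number $-1$ and $\ord_{s=k/2}L_p(f,s)=r$.
\end{lemm}

\begin{proof}
Since $k/2-1$ is even, the integrand is even and $D_{k,r}(\Phi_f^-)=0$. Put $\Xi(t)=\la N\ra^{t/2}L_p(f,k/2+t)$. By \eqref{Lp},
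$$D_{k,r}(\Phi_f^+)=(2/p)^r\,\Xi^{(r)}(0),$$
so $\Xi^{(r)}(0)\neq0$. The functional equation \cite[\S\S I.17--18]{MTT} reads $\Xi(-t)=\pm\Xi(t)$. Its sign is the root number of $f$ if $f$ is not exceptional, and the opposite if $f$ is exceptional.

If $r=1$, then $\Xi$ must be odd, which gives both claims. If $r=2$, then $\Xi$ must be even, so the root number is $-1$ and $\Xi'(0)=0$. In this case $\Xi(0)=0$ too, because the interpolation factor $1-a_p(f)^{-1}$ vanishes.
\end{proof}

\begin{lemm}\label{count}
There is a constant $C_p$, depending only on $p$, with the following property. Let $\Phi\in\Symb(V_k)^{\ord}$, and let $\cP$ be a finite set of primes not dividing $Np$. Suppose that the matrix $\bigl(D_{k,r}(T_\ell T_{\ell'}\Phi)\bigr)_{\ell,\ell'\in\cP}$ has nonzero determinant. Then for at least $|\cP|-C_p$ forms $f\in\cF_k(N)$, the $f$-component $\Phi_f$ of $\Phi$ satisfies $D_{k,r}(\Phi_f)\neq0$.
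\end{lemm}

\begin{proof}
Write $\Phi=\sum_h\Phi_h$, where $h$ runs through the systems of eigenvalues. Then
$$D_{k,r}(T_\ell T_{\ell'}\Phi)=\sum_h D_{k,r}(\Phi_h)\,a_\ell(h)a_{\ell'}(h).$$
Each $h$ contributes a matrix of rank at most one, so $D_{k,r}(\Phi_h)\neq0$ for at least $|\cP|$ systems. Those not coming from $\cF_k(N)$ are the Eisenstein system and the ordinary newforms of level $1$ or $p$. By Hida's theory \cite{Hi}, their number is bounded independently of $k$.
\end{proof}

\subsection{Change of weight}
Consider the surjection $\rho\colon V_k\to\F_p$, $v\mapsto v(1)\bmod p$. If $p\mid c$ and $p\nmid a$, then $(a-c\tau)^{k-2}\equiv1\bmod p$. Hence $\rho$ is equivariant for all such matrices, acting trivially on $\F_p$, and the induced map on symbols commutes with $U_p$ and the $T_\ell$. The following is a standard case of Hida's control theorem.

\begin{lemm}\label{lift}
The map $\rho\colon\Symb(V_k)^{\ord}\to\Symb(\F_p)^{\ord}$ is surjective.
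\end{lemm}

\begin{proof}
As $p\geq5$, we have $\Symb(W)=H^1_c(\Gamma,W)$ for $\Z_p[\Gamma]$-modules $W$ \cite[Proposition 4.2]{AS}. Let $K=\ker\rho$. By the long exact sequence and the right-exactness of $H^2_c$, it suffices to show that $U_p$ is nilpotent on $H^2_c(\Gamma,K/pK)$.

The module $K/pK$ is an extension of $K/pV_k$ by $pV_k/pK\cong\F_p$. The matrices $\smallmat1j0p$ annihilate $K/pV_k$, since for $v\in K$
$$v(P(p\tau-j))\equiv P(-j)v(1)\equiv0\pmod p.$$
On $H^2_c(\Gamma,\F_p)=\F_p$, the operator $U_p$ acts by its degree $p=0$.
\end{proof}

\subsection{The intersection matrix}
The next proposition is proved in \S\ref{sec3}.

\begin{prop}\label{key}
Let $(\eps,d,g)$ be a test datum and let $n\geq2$.
\begin{enumerate}
\item The class $z$ is new at $p$, and $(U_py)\cdot z=\eps\,(y\cdot z)$ for all $y\in H$.
\item The class $\Lambda_n$ belongs to $H\otimes R_n$.
\item Suppose that $S_n\neq0$ in $R_n$. Then there is a class $\ell_0\in(\Z/dp^n)^\times$ such that, for
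$$\cP=\{\ell\text{ prime}:\ \ell\equiv\ell_0\bmod dp^n,\quad \ell^2dp^{n-1}\leq N\},$$
the matrix $(\Lambda_n\cdot T_\ell T_{\ell'}z)_{\ell,\ell'\in\cP}$ over $R_n$ is diagonal with nonzero diagonal entries.
\end{enumerate}
\end{prop}

We first translate it into the language of symbols. Extend the functional $y\mapsto y\cdot z$ from $H$ to $H'$, and apply the ordinary projector. By (1), the resulting symbol $\varphi\in\Symb(V_2)^{\ord}$ still restricts to $y\mapsto y\cdot z$ on $H$.

Let $T=T_\ell T_{\ell'}$. The function $\lambda^r$ is constant modulo $p^{n-1}$ on each $a+p^n\Z_p$, and $\mu_{T\varphi}$ has values in $\Z_p$. Using (1) and (2), we find
\begin{equation}\label{cong}
D_{2,r}(T\varphi)\equiv(U_p^{-n}T\varphi)(\Lambda_n)=\eps^n\,\Lambda_n\cdot Tz\pmod{p^{n-1}}.
\end{equation}
Suppose that $S_n\neq0$. By (3), in each row of $(D_{2,r}(T_\ell T_{\ell'}\varphi))_{\ell,\ell'\in\cP}$ the diagonal entry has strictly smaller valuation than all the others. This matrix therefore has nonzero determinant. If $p,d,n$ are fixed and $N$ is large, the prime number theorem in arithmetic progressions gives
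\begin{equation}\label{size}
|\cP|\gg_{p,d,n}\sqrt N/\log N.
\end{equation}

Finally, the symbols vanishing on $H$ are Eisenstein. So if $f\in\cF_2(N)$ and $\varphi_f\neq0$, then the $f$-component of $z$ is nonzero. By (1) and the definition of $z$,
\begin{equation}\label{support}
\varphi_f\neq0\quad\Longrightarrow\quad f\text{ has level }Np,\quad a_p(f)=\eps,\quad (e_g)_f\neq0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $-d$ be the discriminant of $E$, and use the test datum $(\eta(p),d,\eta)$. By Lemma~\ref{SB}, there is an $n$ independent of $N$ such that $S_n\neq0$. Lemma~\ref{count} and \eqref{size} give $\gg\sqrt N/\log N$ forms with $D_{2,r}(\varphi_f)\neq0$. By \eqref{support} they have level $Np$ and $a_p(f)=\eta(p)$. Lemma~\ref{parity} then gives their root number and order of vanishing.

Since $(e_\eta)_f\neq0$, the integral cycle $e_\eta$ pairs nontrivially with $f(\tau)d\tau$ or with its complex conjugate, hence with both. By Birch's formula, $\int_{e_\eta}f(\tau)d\tau$ is a nonzero multiple of $L(f\otimes\eta,1)$.
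\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Lemma~\ref{SA} provides a test datum with $\eps=-1$, $d=p+1$ and $S_2\neq0$ in $R_2=\F_p$. For $k=2$, we conclude from Lemma~\ref{count}, \eqref{size}, \eqref{support} and Lemma~\ref{parity} as above.

For $k>2$, use Lemma~\ref{lift} to choose $\Phi\in\Symb(V_k)^{\ord}$ with $\rho(\Phi)=\varphi\bmod p$. Then $\mu_{T\Phi}\equiv\mu_{T\varphi}\bmod p$, and $x^{k/2-1}\equiv1\bmod p$ on $\Z_p^\times$. Hence
$$D_{k,1}(T_\ell T_{\ell'}\Phi)\equiv D_{2,1}(T_\ell T_{\ell'}\varphi)\pmod p.$$
By \eqref{cong}, the matrix on the right is invertible modulo $p$. No form in $\cF_k(N)$ is exceptional, so Lemmas~\ref{count} and~\ref{parity} apply. Neither $\cP$ nor $C_p$ depends on $k$.
\end{proof}

\section{Intersection numbers at the cusp}\label{sec3}
We fix a test datum and an integer $n\geq2$, and prove Proposition~\ref{key}.

\subsection{Symmetries of the cycles}
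Let $\pi_1,\pi_2\colon X_0(Np)\to X_0(N)$ be induced by $\tau\mapsto\tau$ and $\tau\mapsto p\tau$.

\begin{lemm}\label{new}
We have $\pi_{1*}z=\pi_{2*}z=0$, and $(U_py)\cdot z=\eps\,(y\cdot z)$ for all $y\in H$.
\end{lemm}

\begin{proof}
By \eqref{gcond},
$$\pi_{2*}e_g=\sum_ug(u)\{\infty,pu/d\}=\eps\,\pi_{1*}e_g.$$
Since $\pi_1w_p=\pi_2$ and $\pi_2w_p=\pi_1$, both maps annihilate $z$. On $H$ we have $U_p+w_p=\pi_2^*\pi_{1*}$, and the image of $\pi_2^*$ is orthogonal to $z$ by the projection formula. As $w_pz=-\eps z$, we obtain
$$(U_py)\cdot z=-(w_py)\cdot z=-y\cdot w_pz=\eps\,(y\cdot z).\qedhere$$
\end{proof}

\begin{lemm}\label{sym}
The class $\Lambda_n$ belongs to $H\otimes R_n$. For every $m$ prime to $Np$,
$$\Lambda_n\cdot T_mz=\Lambda_n\cdot T_me_{g^\sharp}.$$
\end{lemm}

\begin{proof}
The fractions $a/p^n$ all define the same cusp, and $\sum_a\lambda(a)^r=(p-1)\sum_{y\in R_n}y^r$. The substitution $y\mapsto2y$ shows that the last sum is annihilated by $2^r-1$, which is a unit. So $\Lambda_n$ has no boundary.

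Given $a$ prime to $p$, choose integers $a',b$ with $Naa'+bp^n=-1$. The matrix $\smallmat{Na'}{b}{Np^n}{-Na}$ induces $w_N$. It sends $\infty$ to $a'/p^n$ and $a/p^n$ to $\infty$. Thus
$$w_N\{\infty,a/p^n\}=-\{\infty,a'/p^n\}.$$
As $\lambda(a')=-\lambda(a)$ in $R_n$, it follows that $w_N\Lambda_n=-(-1)^r\Lambda_n=-\eps\Lambda_n$.

Similarly, if $Npuu^*+bd=-1$, the matrix $\smallmat{Npu^*}{b}{Npd}{-Npu}$ shows that $w_{Np}\{\infty,u/d\}=-\{\infty,u^*/d\}$. Hence $e_g+w_{Np}e_g=e_{g^\sharp}$. Applying $w_N$ to both entries of the pairing gives
$$\Lambda_n\cdot T_m(-\eps w_pe_g)=(-\eps\Lambda_n)\cdot T_m(-\eps w_{Np}e_g)=\Lambda_n\cdot T_mw_{Np}e_g.$$
Adding $\Lambda_n\cdot T_me_g$ proves the identity.
\end{proof}

\subsection{Localisation at $\infty$}

\begin{lemm}\label{cusp}
Let $x_i$ be finitely many rational numbers whose denominators are prime to $Np$ and at most $N/p^{n-1}$. Let $\nu_i$ be integers with $\sum_i\nu_i=0$, and put
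$$y=\sum_i\nu_i\{\infty,x_i\}\in H,\qquad G(t)=\sum_i\nu_i\,\beta(t-x_i).$$
Then
$$\Lambda_n\cdot y=\sum_a\lambda(a)^r\,G(a/p^n)\qquad\text{in }R_n.$$
\end{lemm}

\begin{proof}
Let $t=a/p^n$, and let $x=b/q$ be one of the $x_i$, in lowest terms. We claim that the images in $X$ of the vertical geodesics above $t$ and $x$ meet only at the cusp $\infty$. The cusps $\infty,t,x$ are distinct. So if the claim fails, there is a matrix $\gamma=\smallmat ABCD\in\Gamma$ such that the geodesic from $\gamma\infty$ to $\gamma x$ meets the vertical line above $t$ in the upper half-plane.

If $C=0$, then $x\equiv t\bmod\Z$, which is false. Hence $|C|\geq Np$. The denominator $q'=|Cb+Dq|$ of $\gamma x$ is prime to $p$, and in particular nonzero. The point $t$ lies strictly between $\gamma\infty$ and $\gamma x$, so
$$\frac1{p^nq'}\leq|t-\gamma x|<|\gamma\infty-\gamma x|=\frac{q}{|C|\,q'}.$$
This gives $|C|<qp^n\leq Np$, a contradiction.

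Now choose a closed disc about the cusp $\infty$, bounded by a high horocycle $\mathbf R/\Z+i\,t_0$. For $t_0$ large, each of our finitely many geodesics meets this disc only in its upper end. Inside the disc, replace the radial part of $y$ by a chain on the horocycle with the same boundary. This does not change the homology class.

With the horocycle oriented to the right, the multiplicity of the new chain is an integer-valued step function that drops by $\nu_i$ at $x_i$. The function $G$ is a step function with the same jumps, because $\sum_i\nu_i=0$. So the multiplicity is $G$ plus a constant, and that constant is $p$-integral.

By the claim, the modified cycle meets $\Lambda_n$ only where the lines above the points $a/p^n$ cross the horocycle. These crossings are transverse and positive. Summing their contributions gives the formula, since the constant contributes a multiple of $\sum_a\lambda(a)^r=0$.
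\end{proof}

\subsection{The first moment}
Let $\Omega(A)$ be the number of prime factors of $A$, counted with multiplicity, and put
$$Y=\sum_a\lambda(a)^rF(a/p^n)\in R_n.$$

\begin{prop}\label{moment}
Let $m$ be a product of primes that are congruent to $-1$ modulo $d$ and do not divide $Np$. If $mdp^{n-1}\leq N$, then
$$\Lambda_n\cdot T_mz=\sum_{AB=m}(-1)^{\Omega(A)}\bigl(Y-\kappa(B)S_n\bigr).$$
\end{prop}

\begin{proof}
By Lemma~\ref{sym} we may replace $z$ by $e_{g^\sharp}$. By \eqref{hecke}, the denominators occurring in $T_me_{g^\sharp}$ divide $md$, so Lemma~\ref{cusp} applies. We have the distribution relation
\begin{equation}\label{dist}
\sum_{j\bmod B}\beta\Bigl(\frac{t+j}B\Bigr)=\beta(t).
\end{equation}
It shows that the function $G$ attached to $T_me_{g^\sharp}$ is
$$G(t)=\sum_{AB=m}\sum_ug^\sharp(u)\,\beta(Bt-Au/d)=\sum_{AB=m}(-1)^{\Omega(A)}F(Bt).$$
The second equality holds because $A\equiv(-1)^{\Omega(A)}\bmod d$ and $g^\sharp$ is odd.

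Substituting $aB^{-1}$ for $a$, we find
$$\sum_a\lambda(a)^rF(Ba/p^n)=\sum_a\bigl(\lambda(a)-\kappa(B)\bigr)^rF(a/p^n).$$
For $r=1$, this equals $Y-\kappa(B)S_n$ by \eqref{FS}. For $r=2$ there is one further term, $\kappa(B)^2\sum_aF(a/p^n)$. It vanishes by \eqref{mass}, since then $\eps=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Parts (1) and (2) are contained in Lemmas~\ref{new} and~\ref{sym}. For (3), take $\ell_0\equiv-1\bmod d$; its class modulo $p^n$ will be chosen below. For distinct $\ell,\ell'\in\cP$ we have $T_\ell T_{\ell'}=T_{\ell\ell'}$, so Proposition~\ref{moment} gives
$$\Lambda_n\cdot T_\ell T_{\ell'}z=-\bigl(\kappa(\ell\ell')-\kappa(\ell)-\kappa(\ell')\bigr)S_n=0.$$
On the diagonal, $T_\ell^2=T_{\ell^2}+\ell$, and we get
$$\Lambda_n\cdot T_\ell^2z=\bigl(Y-2\kappa(\ell)S_n\bigr)-\bigl(Y-\kappa(\ell)S_n\bigr)+Y+\ell Y=(\ell+1)Y-\kappa(\ell)S_n.$$
If $Y\neq0$, choose $\ell_0\equiv1\bmod p^n$; the diagonal entries are then $2Y\neq0$. If $Y=0$, choose $\ell_0\equiv1+p\bmod p^n$. Then $\kappa(\ell)$ is a unit, and the diagonal entries are $-\kappa(\ell)S_n\neq0$.
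\end{proof}

\appendix
\section{Bernoulli sums}

\subsection{Total mass}
By \eqref{dist} and \eqref{gcond},
$$\sum_{j\bmod p}F\Bigl(\frac{t+j}p\Bigr)=\sum_ug^\sharp(u)\,\beta(t-pu/d)=\eps F(t).$$
Summing over all classes modulo $p^n$ and removing those divisible by $p$, we obtain
\begin{equation}\label{mass}
\sum_aF(a/p^n)=(\eps^n-\eps^{n-1})F(0),\qquad F(0)=-\sum_ug^\sharp(u)\,\beta(u/d).
\end{equation}
In particular, $S_n=2(-1)^nF(0)$ when $\eps=-1$.

\subsection{Non-vanishing}

\begin{lemm}\label{SA}
Let $N>p+1$ be a prime. If $p\in\{5,7,11,23\}$, assume that $N\not\equiv1\bmod(p+1)$. Then there is a test datum $(-1,p+1,g)$ with $S_2\neq0$ in $\F_p$.
\end{lemm}

\begin{proof}
Let $d=p+1$, so that $u^*=(Nu)^{-1}$. We first find a unit $u$ with $u^*\neq u$. If $N\not\equiv1\bmod d$, take $u=1$. Otherwise $d\nmid24$ by hypothesis, so there is a unit with $u^2\neq1$, and we take that one.

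Let $g$ have the value $1$ at $u$, the value $-1$ at $-u$, and vanish elsewhere. It satisfies \eqref{gcond} with $\eps=-1$, because $p\equiv-1\bmod d$. Represent $u$ and $u^*$ by integers in $[1,p]$. Then \eqref{mass} gives
$$S_2=2F(0)=\frac{4(u^*-u)}{p+1},$$
which is nonzero modulo $p$ since $0<|u^*-u|<p$.
\end{proof}

\begin{lemm}\label{SB}
Let $\eta$ be an odd quadratic character of conductor $d$ prime to $p$. There is an $n\geq2$, depending only on $p$ and $\eta$, such that the test datum $(\eta(p),d,\eta)$ has $S_n\neq0$ for every prime $N\neq p$ with $\eta(N)=\eta(p)$.
\end{lemm}

\begin{proof}
We have $\eta(u^*)=\eta(-Np)\eta(u)=-\eta(u)$. So $g^\sharp=2\eta$, and $F$ does not depend on $N$. It suffices to show that $\pm S_n$ is the reduction of a nonzero element of $\Z_p$ independent of $n$ and $N$.

If $\eta(p)=-1$, then \eqref{mass} gives $S_n=\pm4L(0,\eta)$, and $L(0,\eta)\neq0$.

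Suppose that $\eta(p)=1$. Then $\nu(a+p^n\Z_p)=F(a/p^n)$ defines a $\Z_p$-valued measure on $\Z_p^\times$, of total mass zero. Consider also the Stickelberger measure
$$\mu_\eta(a+p^n\Z_p)=\sum_{\substack{c\bmod dp^n\\ c\equiv a\bmod p^n}}\eta(c)\,\beta\Bigl(\frac c{dp^n}\Bigr).$$
By Iwasawa's construction \cite[Theorem 7.10]{Wa}, the Kubota--Leopoldt function is
$$L_p(s,\eta\omega)=-\int_{\Z_p^\times}\la x\ra^{-s}\,d\mu_\eta(x).$$
The substitution $c=ad-up^n$ has $\eta(c)=-\eta(u)$, and it shows that $\nu(a+p^n\Z_p)=-2\mu_\eta(ad+p^n\Z_p)$. Since both measures have total mass zero on $\Z_p^\times$,
$$S_n\equiv2\int_{\Z_p^\times}\lambda\,d\nu=\frac4p\int_{\Z_p^\times}\log_p(x)\,d\nu(x)=-\frac8p\,L_p'(0,\eta\omega)\pmod{p^{n-1}}.$$
Ferrero and Greenberg \cite{FG} proved that $L_p'(0,\eta\omega)\neq0$ when $\eta(p)=1$.
\end{proof}

\end{document}
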